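\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\setlist[enumerate]{label=(\alph*)}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\TC}{\operatorname{TC}}
\newcommand{\TP}{\operatorname{TP}}
\newcommand{\Tot}{\operatorname{Tot}}
\newcommand{\fib}{\operatorname{fib}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Fil}{\operatorname{Fil}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\val}{\operatorname{val}}
\newcommand{\Syn}{\operatorname{Syn}}
\newcommand{\Fr}{\operatorname{Fr}}
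\newcommand{\can}{\mathrm{can}}
\newcommand{\sh}{\operatorname{sh}}
\newcommand{\ku}{\mathrm{ku}}
\newcommand{\KU}{\mathrm{KU}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\MW}{\mathrm{MW}}
\newcommand{\BP}{\mathrm{BP}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\Sph}{\mathbb S}
\newcommand{\OO}{\mathcal O}
\newcommand{\m}{\mathfrak m}

\title[Integral algebraic K-theory of $\ku$]{Integral algebraic K-theory\\ of connective complex K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Away from the primes $2$ and $3$, we compute the odd algebraic $K$-groups of $\mathrm{ku}$ and the orders of the even ones, in terms of $K_\ast(\mathbb Z)$ and the action of the Morava stabilizer group on the Lubin--Tate ring of height $2$. With no primes inverted, the relative group $K_{2i-2}(\mathrm{ku},\mathbb Z)$ has order $((i-2)!)^2|C_i|$, where $C_i$ is the torsion subgroup of $K_{2i-3}(\mathrm{ku},\mathbb Z)$. At primes $p\geq5$ we identify $C_i$ with an explicit finite module of coinvariants, dual to a variant of the divided $\beta$-family.
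\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Motivation and previous works}
The algebraic $K$-theory of the connective complex K-theory spectrum $\ku$ is the basic example of chromatic redshift, and it is the cohomology theory associated with $2$-vector bundles \cite{BDRR}. Lee \cite{Lee} computed the integral homotopy groups of $\THH(\ku)$ with the motivic spectral sequence, and named the computation of $K(\ku)$ as the eventual goal. In this paper, we use the motivic spectral sequence for $\TC(\ku)$ to study the integral groups $K_\ast(\ku)$ in all degrees.

Several approximations to these groups are known. Ausoni \cite{A10} computed the mod $(p,v_1)$ homotopy groups for $p\geq5$. Schrimpel \cite{Sch} computed the mod $(p,v_1)$ syntomic cohomology at all odd primes, following the work of Hahn, Raksit and Wilson \cite{HRW} on the Adams summand. The rationalization is due to Ausoni and Rognes \cite{AR12}, and the $K(1)$-localization to Devalapurkar and Raksit \cite{DR}. To our knowledge, the integral groups had been determined only through degree $3$ \cite{ADR}.

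\begin{remark}
Our first step filters $\TC(\ku)$ by powers of the Bott class and counts orders. This method goes back to Brun \cite{Brun} and Angeltveit \cite{Ang}. The closest earlier work is that of Angelini-Knoll and Bay\i nd\i r \cite{AKB}, who use it together with the motivic filtration to find the orders of infinitely many $K$-groups of connective Morava K-theory.

For the formal differential graded algebra $\Z[\beta]$ in place of $\ku$, the groups in Theorem \ref{thm:rel} are as stated there with $C_i=0$. This is the computation of Angeltveit and Gerhardt \cite{AG} for the coordinate axes, translated by a theorem of Land and Tamme \cite{LT}. The groups $C_i$ thus come from the $k$-invariants of $\ku$, and most of this paper is spent on them.
\end{remark}

\begin{remark}
Local Tate duality identifies $H^2(\mathbb Q_p,\Z_p(i))$ with the coinvariants of $\Z_p^\times$ on $\pi_{2i-2}\KU_p$. Theorem \ref{thm:top} is an analogue at height $2$. That $K(\ku)$ should satisfy such an arithmetic duality is an idea of Rognes \cite{Rog}, based on the mod $(p,v_1)$ computations. We understand that Devalapurkar, Hahn and Rognes have announced work on a general duality theorem. We do not use any such theorem.
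\end{remark}

\subsection{Main Results}
Let $K(\ku,\Z)$ be the fiber of $K(\ku)\to K(\Z)$. For $i\geq2$, let $C_i$ be the torsion subgroup of $K_{2i-3}(\ku,\Z)$.

\begin{theorem}\label{thm:rel}
For every $i\geq 2$, the group $C_i$ is finite and
\[
K_{2i-1}(\ku,\Z)\cong\Z\oplus C_{i+1},\qquad |K_{2i-2}(\ku,\Z)|=((i-2)!)^2\,|C_i|.
\]
The summand $\Z$ is the image of $\pi_{2i-1}BSL_1(\ku)$. The group $C_i$ has no $p$-torsion if $i<2p+2$.
\end{theorem}

To describe $C_i$ at a prime $p$, let $E$ be the Morava $E$-theory of the Honda formal group of height $2$ over $\F=\F_{p^2}$. Thus
\[
E_\ast=W[[u_1]][u^{\pm1}],\qquad W=W(\F),\qquad |u|=-2.
\]
Let $\m=(p,u_1)$, and let $G$ be the kernel of the determinant $\Sph_2\to\Z_p^\times$ on the Morava stabilizer group. Put
\[
N(i)=\left\lfloor\frac{i-3}{p-1}\right\rfloor,\qquad m_0=1,\qquad m_n=p^n+p^{n-1}-1\quad(n\geq1).
\]

\begin{theorem}\label{thm:top}
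If $i$ is odd, then $C_i$ is a $2$-group. For $p\geq5$ and any $i\geq3$, the following hold.
\begin{enumerate}
\item The $p$-primary part of $C_i$ is determined by an isomorphism of $W$-modules
\[
W\otimes C_i\cong\big(E_{2i}/\m^{N(i)}\big)_G.
\]
\item The dimension of $C_i/p$ is the number of pairs of integers $(s,m)$ with
\begin{equation}\label{eq:pairs}
i-2=(p+1)s+(p-1)m,\qquad s\geq1,\qquad 1\leq m\leq m_{\val_p(s)}.
\end{equation}
\item Suppose that $i<(p+1)^2$. Then $C_i\otimes\Z_p$ is $\Z/p$ if $i$ is a multiple of $p+1$ other than $p+1$, and is zero otherwise.
\end{enumerate}
\end{theorem}

The right-hand side of (a) consists of the coinvariants of a finite group acting on a finite module. The numbers $m_n$ are those that govern the divided $\beta$-family in \cite{MRW}.

\begin{theorem}\label{thm:abs}
After inverting $2$, the map $K_\ast(\ku)\to K_\ast(\Z)$ is surjective, and for $k\geq1$ we have
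\begin{align*}
K_{4k-1}(\ku)&\cong\Z\oplus K_{4k-1}(\Z), & |K_{4k}(\ku)|&=((2k-1)!)^2\,|K_{4k}(\Z)|,\\
K_{4k+1}(\ku)&\cong\Z^2\oplus C_{2k+2}, & |K_{4k+2}(\ku)|&=((2k)!)^2\,|C_{2k+2}|\,|K_{4k+2}(\Z)|.
\end{align*}
Also after inverting $2$, there are short exact sequences
\[
0\to K_n(\ku)\to K_n(\KU)\to K_{n-1}(\Z)\to0.
\]
\end{theorem}

For example, away from $6$ we find that $K_{21}(\ku)\cong\Z^2\oplus\Z/5$ and that $K_{22}(\ku)$ has order $5^5\cdot7^2\cdot691$. We do not determine the $2$-part of $C_i$, its $3$-part for even $i$, or the isomorphism types of the even groups.

\subsection{Outline}
Section 2 recalls the motivic spectral sequence and the known computations that we use. In Section 3 we prove Theorem \ref{thm:rel} and identify $C_i$ at odd primes with the third syntomic cohomology group of $\ku$. In Section 4 we show that, after inverting $v_2$, the third cohomology is the functor of $G$-coinvariants. Section 5 shows that nothing is lost by this localization, which proves Theorem \ref{thm:top}. Theorem \ref{thm:abs} is proved in Section 6.

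\subsection{Notations and Conventions}
\begin{itemize}
\item A prime $p$ is fixed, and $\THH$, $\TC$ and related spectra are $p$-completed unless we say otherwise.
\item We write $\beta\in\pi_2\ku$ for the Bott class, $\ell$ for the Adams summand, $j$ for the connective image of $J$ spectrum, and $\mu_n$ for the group of $n$-th roots of unity.
\item Complexes are indexed cohomologically, $(-)^\vee$ is the Pontryagin dual, and $\doteq$ means equality up to a unit.
\end{itemize}

\section{Preliminaries}
\subsection{Syntomic Cohomology}
Let $M^\bullet$ be a cosimplicial cyclotomic spectrum whose terms are connective and even. Its syntomic complex of \emph{weight} $i$ is
\begin{equation}\label{eq:syn}
\Syn(M^\bullet)(i)=\Tot\fib\big(\can-\varphi:\pi_{2i}(M^\bullet)^{hS^1}\to\pi_{2i}(M^\bullet)^{tS^1}\big).
\end{equation}
The double-speed Whitehead towers of the fixed points and Tate constructions give a complete and exhaustive filtration of $\Tot\TC(M^\bullet)$. Its spectral sequence has the form
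\begin{equation}\label{eq:mss}
H^s(\Syn(M^\bullet)(i))\Rightarrow\pi_{2i-s}\Tot\TC(M^\bullet),
\end{equation}
and the differentials raise $s$ by at least $3$. In all our examples it is concentrated in $0\leq s\leq3$, so it converges strongly.

By \cite[\S\S3--4]{HRW}, there is a connective $\mathbb E_\infty$-ring $\MW$ with an $\mathbb E_\infty$-map to $\MU$ that is surjective on homotopy groups, such that $B^\bullet=\MW^{\otimes(\bullet+1)}$ has the following properties. Each $\pi_\ast B^q$ is a polynomial ring of finite type on even generators, and $\THH(B^\bullet)\to B^\bullet$ is a map of cyclotomic $\mathbb E_\infty$-rings. We map $B^\bullet$ to $\ku$ through the $\mathbb E_\infty$-orientation of \cite{Joa}.

For $R=\ku$ or $\Z$, the homotopy groups of $\THH(R/B^q)$ are even and free over $R_\ast$ \cite[Prop.~2.2.2]{Lee}. For these cosimplicial rings, \eqref{eq:mss} is the motivic spectral sequence for $\TC(R)$. We write
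\[
X(i)=\Syn(\THH(\ku/B^\bullet))(i),\qquad Z(i)=\Syn(\THH(\Z/B^\bullet))(i),
\]
and $F(i)=\fib(X(i)\to Z(i))$.

The rings $A=\TC^-(\ku/B^q)$ and $A=\TP(\ku/B^q)$ are even. Hence a graded $\MU_\ast\MU$-comodule $M$ gives modules $A_\ast\otimes_{\MU_\ast}M$ that are independent of the orientation and functorial in $A$. Using these modules in \eqref{eq:syn} defines a complex $X(i;M)$, whose cohomology we denote by $H^s(i;M)$.

Let $\OO$ be the unit comodule. We also write $\m$ for its invariant ideal $(p,v_1)$. The sequence $(p,v_1)$ is regular on $A_\ast$, because it is regular on $\THH_\ast(\ku/B^q)$. Therefore short exact sequences of comodules built from $\OO$, $\OO/p$ and $\OO/\m$ give long exact sequences. For an invariant ideal $I$ containing a power of $\m$, we define $X(i;\OO/(I,v_2^\infty))$ as the cofiber of $X(i;\OO/I)\to X(i;v_2^{-1}\OO/I)$. If a generalized Moore spectrum $V$ realizes $\OO/I$, then each $V\otimes A$ is even, and we obtain versions of \eqref{eq:mss} for $V\otimes\TC(\ku)$, for its $v_2$-telescope, and for the cofiber of the map between them.

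\subsection{The Integers}
Put $T^\bullet=\THH(\Z/B^\bullet)$ and $T(n)=\Tot\pi_{2n}T^\bullet$. The motivic form of B\"okstedt's computation is
\begin{equation}\label{eq:bok}
T(0)=\Z_p,\qquad T(n)=(\Z_p/n)[-1]\quad(n\geq1).
\end{equation}
For $i\geq1$ the complex $Z(i)$ has cohomology only in degrees $1$ and $2$. See \cite{BL} and the comparison theorems of \cite[\S5]{HRW}.

For a connective spectrum $A$, let $A^{\mathrm{triv}}$ be $A$ with the trivial cyclotomic structure, and let $\sh(A)=\tau_{\geq0}A^{t\mu_p}$ be the cyclotomic shift of $A^{\mathrm{triv}}$. It receives a cyclotomic map from $A^{\mathrm{triv}}$.

\begin{theorem}[{\cite{BM}, \cite[\S\S0.1--0.2]{DR}}]\label{thm:Z}
Let $p$ be odd.
\begin{enumerate}
\item There is an equivalence
\[
\TC(\Z)\simeq j\oplus\Sigma j\oplus\bigoplus_{0\leq k\leq p,\ k\neq1,p-1}\Sigma^{2k-1}\ell.
\]
The summand $\Sph\oplus\Sigma\Sph$ of $\TC(\Sph)$ maps to $j\oplus\Sigma j$ by the unit maps.
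\item There is an equivalence $\THH(\Z)\simeq\sh(j)$ of cyclotomic $\mathbb E_\infty$-rings.
\end{enumerate}
\end{theorem}

\subsection{Mod \texorpdfstring{$(p,v_1)$}{(p,v1)} Syntomic Cohomology}
\begin{theorem}[{\cite{A10}, \cite[Thm.~6.4, Cor.~6.5]{Sch}}]\label{thm:AS}
Let $p$ be odd. There is a class $b\in H^0(p+1;\OO/\m)$ with $b^{p-1}\doteq v_2$ such that $H^\ast(\ast;\OO/\m)$ is the free $\F_p[b]$-module on
\[
\Lambda(\partial,\lambda_1,a_1)\ \oplus\ \Lambda(a_1)\{\xi_1,\dots,\xi_{p-1}\}\ \oplus\ \Lambda(\lambda_1)\{\rho_2,\dots,\rho_p\}.
\]
The classes $\partial,\lambda_1,a_1,\xi_k,\rho_k$ lie in $H^1$ and have weights $0,p,p+2,k,k$, respectively. The motivic spectral sequence for $V(1)_\ast\TC(\ku)$ collapses.
\end{theorem}

Here $\partial$ is the boundary of $1\in\TP_0$, and $\lambda_1$ maps to the class of the same name in $\THH$. We have renamed the classes $\xi_k$ and $\rho_k$ by their weights.

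\begin{corollary}\label{cor:range}
Let $p$ be odd.
\begin{enumerate}
\item $H^3(i;\OO/\m)$ is $\F_p$ if $i\in\{2(p+1),3(p+1),\dots\}$, and is zero otherwise.
\item $H^\ast(i;\OO/(\m,v_2^\infty))$ is zero for $i>p+1$. For $i=p+1$ it has basis $\lambda_1a_1/b\in H^2$ and $\partial\lambda_1a_1/b\in H^3$. The groups $H^0$ occur only in negative weights.
\item If $I=\m^r$ or $I=(p,v_1^r)$ with $r\leq N(i)$, then $H^3(i;\OO/I)\cong H^3(i;v_2^{-1}\OO/I)$.
\end{enumerate}
\end{corollary}
\begin{proof}
The only generator in $H^3$ is $\partial\lambda_1a_1$. This class and $\lambda_1a_1$ have weight $2p+2$, and all other generators have smaller weight. This gives (a) and (b). In (c), $\OO/I$ is built from copies of $v_1^k\cdot\OO/\m$ with $k<N(i)$. Since $i-k(p-1)\geq p+2$, the claim follows from (b).
\end{proof}

\section{The \texorpdfstring{$\beta$}{beta}-adic Filtration}
In this section $p$ is any prime.

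\subsection{Even Quotients}
Filter $\ku$ by the covers $\tau_{\geq2w}\ku$, and give $B^\bullet$ the trivial filtration. This induces a filtration $\Fil^w$ on $\THH(\ku/B^\bullet)$. The spectrum $\Fil^w$ is $2w$-connective, and the Frobenius maps it to $(\Fil^{pw})^{t\mu_p}$ \cite[\S3, App.~A]{AMMN}. Hence the quotients
\[
M_w^\bullet=\THH(\ku/B^\bullet)/\Fil^{w+1}
\]
form a tower of cosimplicial cyclotomic spectra with $M_0^\bullet=T^\bullet$.

The associated graded of $\ku$ is the free $\mathbb E_1$-$\Z$-algebra on $\beta$. The usual formula for $\THH$ of a free algebra gives $S^1$-equivariant equivalences
\begin{equation}\label{eq:gr}
\gr^w\simeq T^\bullet\otimes\big(S^1_+\wedge_{\mu_w}(S^2)^{\wedge w}\big)\qquad(w\geq1).
\end{equation}

\begin{lemma}
Each $M_w^q$ is even.
\end{lemma}
\begin{proof}
We have $\pi_\ast\gr^\ast=\pi_\ast T^q[\beta]\otimes\Lambda(\sigma\beta)$, where $\beta$ and $\sigma\beta$ have filtration $1$. So the cofiber of $\beta$ on the filtered object has nonzero graded pieces only in filtrations $0$ and $1$. Its quotient by filtration $w+1$ is therefore $\THH(\ku/B^q)/\beta$ for every $w\geq1$. We obtain cofiber sequences
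\[
\Sigma^2M_{w-1}^q\to M_w^q\to\THH(\ku/B^q)/\beta.
\]
The right-hand term is even, since $\THH_\ast(\ku/B^q)$ is even and free over $\ku_\ast$. The lemma follows by induction on $w$.
\end{proof}

Put $X_w(i)=\Syn(M_w^\bullet)(i)$. The connectivity of $\Fil^w$ tends to infinity, so homotopy fixed points and Tate constructions commute with the limit of the tower. All the spectra involved are even, and the Milnor sequence gives $X(i)\simeq\lim_wX_w(i)$. Thus $F(i)$ has a complete filtration with graded pieces
\[
F_w(i)=\fib\big(X_w(i)\to X_{w-1}(i)\big),\qquad w\geq1.
\]

\subsection{Graded Pieces}
\begin{proposition}\label{prop:gr}
Put $n=i-1-w$. If $n<0$, then $F_w(i)=0$. If $n=0$, then $F_w(i)\simeq\Z_p[-1]$. If $n>0$, then $F_w(i)$ has a finite filtration with graded pieces
\[
(\Z_p/n)[-2],\qquad(\Z_p/w)[-2],\qquad(\Z_p/k\otimes^L\Z/w)[-3]\quad(1\leq k<n).
\]
\end{proposition}
\begin{proof}
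Since $pw\geq w+1$, the Frobenius gives a map $M^\bullet_{w-1}\to(M^\bullet_w)^{t\mu_p}$ through which the Frobenius maps of both $M^\bullet_w$ and $M^\bullet_{w-1}$ factor. This is a null-homotopy of the map that $\varphi$ induces between the fibers. So we may omit $\varphi$ from \eqref{eq:syn} when computing $F_w(i)$.

For a connective even spectrum $M$ with an $S^1$-action, $\can$ is injective on $\pi_{2i}$ with cokernel $\pi_{2i-2}M_{hS^1}$. It follows that
\[
F_w(i)\simeq\Tot\fib\big(\pi_{2i-2}(M_w^\bullet)_{hS^1}\to\pi_{2i-2}(M_{w-1}^\bullet)_{hS^1}\big)[-1].
\]
The kernel and cokernel of this map are $\pi_{2i-2}$ and $\pi_{2i-3}$ of
\[
(\gr^w)_{hS^1}\simeq\big(T^\bullet\otimes(S^2)^{\wedge w}\big)_{h\mu_w}.
\]
The group $\mu_w$ acts trivially on the homotopy groups, which are even and torsion-free. In the homotopy orbit spectral sequence, the classes of odd total degree are torsion. Those of even total degree lie in $H_0$, which is torsion-free. So the spectral sequence collapses.

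Thus the kernel is $\pi_{2n}T^\bullet$, and the cokernel has a filtration with graded pieces $\pi_{2k}T^\bullet/w$ for $0\leq k<n$. Hence $F_w(i)$ is built from $T(n)[-1]$ and the complexes $(T(k)/w)[-2]$. Now apply \eqref{eq:bok}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:rel}]
The filtration also exists on absolute $\THH$, before completion. For $w\geq1$ the Frobenius maps on $\gr^w$ are null. Moreover $(\gr^w)^{tS^1}$ is profinitely complete, being a shifted $\mu_w$-Tate construction of a bounded below spectrum. So by \cite{NS}, integral relative $\TC$ has a complete filtration with graded pieces $\Sigma(\gr^w)_{hS^1}$. These are $(2w+1)$-connective and of finite type. By \cite{DGM}, the groups $K_n(\ku,\Z)$ are therefore finitely generated, and their $p$-completions are the groups $\TC_n(\ku,\Z)$. We may thus work one prime at a time.

By Proposition \ref{prop:gr}, $F(i)=0$ for $i\leq1$. For $i\geq2$, the complex $F(i)$ receives a map from $F_{i-1}(i)=\Z_p[-1]$, and the cofiber has finite cohomology concentrated in degrees $2$ and $3$. In particular $H^1(F_{i-1}(i))\cong H^1(F(i))$. The two cohomology groups of $\Z_p/k\otimes^L\Z/w$ have the same order. Hence $|H^2(F(i))|/|H^3(F(i))|$ is the $p$-part of
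\[
\prod_{w=1}^{i-2}w(i-1-w)=((i-2)!)^2.
\]
A contribution to $H^3$ requires that $p$ divide both $w$ and $k$, which forces $i\geq2p+2$.

There is no room for differentials in the motivic spectral sequence. So $\TC_{2i-2}(\ku,\Z)=H^2(F(i))$, and there is an exact sequence
\[
0\to H^3(F(i+1))\to\TC_{2i-1}(\ku,\Z)\to H^1(F(i))=\Z_p\to0.
\]
Therefore $C_i\otimes\Z_p=H^3(F(i))$, and it remains only to identify the free summand.

Put $n=i-1$. We have seen that the lowest homotopy group $\pi_{2n+1}\Fil^n\TC(\ku)=H^1(F_n(i))$ maps isomorphically to $H^1(F(i))$. Let $R=\tau_{\leq2n-2}\ku$, with its Whitehead filtration. The map $\THH(\ku)\to\THH(R)$ is an equivalence on $\gr^w$ for $w<n$, so $\TC(\ku,R)$ is the fiber of $\Fil^n\TC(\ku)\to\Fil^n\TC(R)$. The target is $(2n+2)$-connective because $\pi_{2n}\gr^n\THH(R)=\pi_{2n}R=0$. Hence $\TC_{2n+1}(\ku,R)$ maps onto $H^1(F(i))$. Finally, the inclusion of units induces an isomorphism $\pi_{2n}\ku\cong K_{2n+1}(\ku,R)$ by \cite[Prop.~1.2]{W78}.
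\end{proof}

\begin{corollary}\label{cor:H3}
If $p$ is odd and $i\geq2$, then $C_i\otimes\Z_p\cong H^3(X(i))$. This group is zero for odd $i$.
\end{corollary}
\begin{proof}
We have $\TC_{2i-2}(\ku)=H^2(X(i))$ and $\TC_{2i-2}(\Z)=H^2(Z(i))$. By Theorem \ref{thm:Z}(a), $\TC(\Sph)\to\TC(\Z)$ is surjective on even homotopy groups. So $H^2(X(i))\to H^2(Z(i))$ is surjective, and $H^3(F(i))\cong H^3(X(i))$.

Since $H^4(X(\ast))=0$, we have $H^3(X(\ast))/(p,v_1)=H^3(\ast;\OO/\m)$. This lies in even weights by Corollary \ref{cor:range}(a). The weights are bounded below and $v_1$ has even weight, so the last claim follows from Nakayama's lemma.
\end{proof}

\section{Top Syntomic Cohomology}
Until the end of Section 5 we assume that $p\geq5$, so that $V(1)$ is a commutative ring spectrum up to homotopy.

\subsection{Two Products}
Let $h_0=[t_1]$ and $h_1=[t_1^p]$ be the usual self-extensions of the comodule $\OO/\m$. They give classes in $H^1(\ast;\OO/\m)$ of weights $p-1$ and $p^2-p$.

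\begin{lemma}\label{lem:prod}
Multiplication by $h_0$ and multiplication by $h_1$ are both surjective as maps
\[
H^2(\ast;v_2^{-1}\OO/\m)\to H^3(\ast;v_2^{-1}\OO/\m).
\]
\end{lemma}
\begin{proof}
The target is free of rank one over $\F_p[b^{\pm1}]$, so it suffices to show that the maps are nonzero.

A generator of $\TC_1(\ku)=\TC_1(\Z)$ is the bottom class of the summand $\Sigma j$. Its product with $\alpha_1$ is nonzero in $V(1)_\ast\Sigma j$. The groups $H^1(1;\OO/\m)$ and $H^2(p;\OO/\m)$ are spanned by $\xi_1$ and $\partial\lambda_1$, so
\begin{equation}\label{eq:h0}
h_0\xi_1\doteq\partial\lambda_1.
\end{equation}
Hence $h_0\xi_1a_1\neq0$.

The complex $X(\ast;\OO/\m)$ is the limit of a diagram of ordinary graded commutative $\F_p$-algebras. The $p$-th power map of this diagram induces a ring endomorphism $\Fr$ of $H^\ast(\ast;\OO/\m)$. It multiplies weights by $p$, fixes $\partial$, and sends $h_0$ to $h_1$. By Theorem \ref{thm:AS},
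\[
\Fr(\lambda_1)=c\,b^{p-2}a_1+c'v_2\xi_1
\]
for some $c,c'\in\F_p$.

To see that $c\neq0$, map to the cobar complex $\THH_\ast(\ku/\MU^{\otimes(\bullet+1)})/\m$, in which $v_2=0$. There $\lambda_1$ is represented by a unit multiple of $\sigma^2t_1$. By \cite[Lem.~3.2.8(b), \S4.3]{Lee}, we have $(\sigma^2t_1)^p\doteq\sigma^2t_2$ modulo $p$, and $\sigma^2t_2$ represents a generator of $\THH_{2p^2-1}(\ku)\cong\Z_p$. This generator is nonzero in $V(1)$-homotopy. Indeed, the retract $\THH(\ell)$ contains an integral class $\lambda_2$ of that degree with nonzero reduction \cite{AR02,A05}. So $c\neq0$.

Now apply $\Fr$ to \eqref{eq:h0} and multiply by $\lambda_1$. Since $\partial\lambda_1\xi_1\in H^3(p+1;\OO/\m)=0$, we obtain
\[
h_1\Fr(\xi_1)\lambda_1\doteq b^{p-2}\partial\lambda_1a_1\neq0.\qedhere
\]
\end{proof}

\subsection{The Residue}
Restriction of scalars along $\ku\to\Z$ induces a transfer $\THH(\Z)\to\THH(\ku)$ of cyclotomic $\THH(\ku)$-modules. Let $\THH^{\log}$ be its cofiber, and put $\TC^{\log}=\TC(\THH^{\log})$. Let $Q$ be the cofiber of $\TC(\ku)\to L_{T(2)}\TC(\ku)$.

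By Theorem \ref{thm:Z}(a), $V(1)_\ast\TC(\Z)$ vanishes above degree $2p-1$. In degree $2p-1$ it is spanned by the bottom class of $\Sigma^{2p-1}\ell$. In particular $\TC(\ku)\to\TC^{\log}$ is a $T(2)$-equivalence. Passing to cofibers gives a $\TC(\ku)$-linear map
\[
r:\Sigma\TC(\Z)\to Q.
\]
The next lemma is a form of the relation $b\cdot d\log\beta=a_1$ from the logarithmic picture described in \cite[\S10]{A05} and \cite{A10}.

\begin{lemma}\label{lem:dlog}
We have $r(\lambda_1)\doteq\lambda_1a_1/b$ in $V(1)_{2p}Q$.
\end{lemma}
\begin{proof}
By Theorem \ref{thm:AS}, $V(1)_1Q$ is spanned by $a_1/b$. By linearity it suffices to show that $r(1)\neq0$ in this group.

The transfer sends $1$ to $[\ku]-[\Sigma^2\ku]=0$. Since $\THH_1(\ku)=0$, there is a unique class $d\in\pi_1\THH^{\log}$ with boundary $1$. Its reduction is likewise the unique such class in $V(1)$-homotopy.

We claim that $\beta d=\pm\sigma\beta$. This can be checked before $p$-completion. The group $\pi_3\THH^{\log}=\THH_3(\ku)\cong\Z$ embeds in $\THH_3(\KU)\otimes\mathbb Q$. In the Hochschild homology of $\mathbb Q[\beta^{\pm1}]$, the class $d$ is $\pm\beta^{-1}\sigma\beta$ by the usual residue formula. This proves the claim.

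The class $b$ maps to Ausoni's class $b_1\in V(1)_{2p+2}\THH(\ku)$, and $b_1\cdot\sigma\beta\doteq\beta a_1$ is nonzero for $p\geq5$; see \cite[\S4]{A10} and \cite[Thm.~9.15]{A05}. The groups $V(1)_\ast\THH(\Z)$ lie in degrees congruent to $0$, $-1$ or $-2$ modulo $2p$. So this product, of degree $2p+5$, remains nonzero in $V(1)_\ast\THH^{\log}$. It follows that $b_1d\neq0$.

Suppose that $r(1)=0$. Then $1$ has a lift $\tilde d\in V(1)_1\TC^{\log}$ that vanishes $T(2)$-locally. So does $b\tilde d$. But $V(1)_{2p+3}\TC^{\log}=V(1)_{2p+3}\TC(\ku)$ injects into the localization by Theorem \ref{thm:AS}. Hence $b\tilde d=0$, which contradicts $b_1d\neq0$.
\end{proof}

Given $e\geq1$, let $m$ be a sufficiently large power of $p$. By \cite{HS}, the ideal $J=(p^e,v_1^m)$ is realized by a generalized Moore spectrum $V$, and there is a map
\[
\iota:\Sigma^{2(p-1)(m-1)}V(1)\to V
\]
realizing multiplication by $p^{e-1}v_1^{m-1}$. These ideals $J$ are cofinal with the powers of $\m$. Put $i_J=2+(p-1)m$.

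\begin{proposition}\label{prop:socle}
The map $\iota_\ast:H^3(p+1;v_2^{-1}\OO/\m)\to H^3(i_J;v_2^{-1}\OO/J)$ is injective.
\end{proposition}
\begin{proof}
The source maps isomorphically to $H^3(p+1;\OO/(\m,v_2^\infty))$. So it suffices to prove injectivity on $H^3$ for the map
\[
K_0=X(p+1;\OO/(\m,v_2^\infty))\longrightarrow K=X(i_J;\OO/(J,v_2^\infty)).
\]
Filter $\OO/J$ by copies of $\OO/\m$ indexed by monomials. By Corollary \ref{cor:range}(b), only the monomials $p^kv_1^{m-1}$ contribute in weight $i_J$. So $K$ is built from $e$ copies of $K_0$, each with cohomology $\F_p$ in degrees $2$ and $3$, and $\iota$ is the inclusion of the first. In particular $H^2(K_0)\to H^2(K)$ is injective.

Since $V_\ast\ell=\Z/p^e[v_1]/v_1^m$, the class $\iota_\ast\lambda_1\in V_\ast\TC(\Z)$ is divisible by $p^{e-1}$. By Lemma \ref{lem:dlog}, so is $\iota_\ast(\lambda_1a_1/b)\in V_{2i_J-2}Q$. The spectral sequence for $V_\ast Q$ has no $H^0$ in this degree, so it gives a homomorphism $V_{2i_J-2}Q\to H^2(K)$. Therefore $H^2(K)$ contains a nonzero multiple of $p^{e-1}$, and has order at least $p^e$. This forces all the connecting homomorphisms of the filtration of $K$ to vanish. Hence $H^3(K_0)\to H^3(K)$ is injective.
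\end{proof}

\subsection{Coinvariants}
We first recall some facts about $G$. The group $\Sph_2$ is the unit group of the maximal order in the quaternion division algebra over $\mathbb Q_p$. We have $G=G_1\rtimes\mu_{p+1}$ with $G_1$ pro-$p$, and $\mu_{p+1}$ acts on $u$ through a faithful character. In $E_\ast$ we have $v_1=u_1u^{1-p}$ and $v_2=u^{1-p^2}$. An element $g$ acts on the image of $\BP_\ast$ by the right unit formulas, with $t_k$ replaced by an element $t_k(g)\in E_\ast$. Modulo $\m$, the function $u^{p-1}t_1$ is a surjective homomorphism $G_1\to\F$. Its kernel $U$ consists of the elements congruent to $1$ modulo $p$, and is the commutator subgroup of $G_1$ \cite{Rie}.

Let $\mathcal C$ be the category of $E_0$-modules of finite length with a continuous semilinear $G$-action. Its simple objects are the modules $E_{2i}/\m$ with $i\in\Z/(p+1)$. Gross and Hopkins \cite{GH} construct a $G$-equivariant isomorphism $\Omega^1_{E_0/W}\cong E_4$. Together with local duality, it gives
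\begin{equation}\label{eq:GH}
(M_G)^\vee\cong\Hom_{E_0,G}\big(M,E_4/(p^\infty,u_1^\infty)\big)\qquad(M\in\mathcal C).
\end{equation}

\begin{lemma}
There is a $W$-linear functor $Y$ from $\mathcal C$ to complexes, taking short exact sequences to triangles, such that
\[
Y\big((E_\ast\otimes_{\MU_\ast}M)_{2i}\big)\simeq W\otimes X(i;v_2^{-1}M)
\]
naturally in comodules $M$ built from finitely many shifts of $\OO/\m$.
\end{lemma}
\begin{proof}
The spectrum $\KU_p$ is the infinite $p$-cyclotomic extension of the $K(1)$-local sphere. By cyclotomic redshift \cite[Thm.~B]{BCSY}, $L_{T(2)}K(\KU_p)$ is therefore a commutative algebra over the infinite $p$-cyclotomic extension of the $T(2)$-local sphere. The $K(2)$-localization of that extension is $E^{hG^\pm}$. Here $G^\pm$ is a subgroup of $\mathbb G_2=\Sph_2\rtimes\mathrm{Gal}(\F/\F_p)$ that meets $\Sph_2$ in $G$ and surjects onto the Galois group \cite{Wes,CSY}. We have $L_{T(2)}K(\ku_p)\simeq L_{T(2)}K(\KU_p)$ by \cite{BlM}, since $K(\Z_p)$ is $T(2)$-acyclic. So the trace makes $L_{K(2)}\TC(\ku)$ a commutative $E^{hG^\pm}$-algebra.

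Let $A$ be $\TC^-(\ku/B^q)$ or $\TP(\ku/B^q)$. By Lubin--Tate theory, $\pi_\ast(A\otimes E)/\m^n$ is a pro-Galois extension of $v_2^{-1}A_\ast/\m^n$ with group $\mathbb G_2$. It is flat over $E_\ast/\m^n$, since $(p,v_1)$ is regular on $A_\ast$. By the previous paragraph it receives an equivariant map from the ring of locally constant functions $\mathbb G_2/G^\pm\to E_\ast/\m^n$. Its fiber $\tilde A_n$ over the identity coset is a pro-Galois extension of $W\otimes v_2^{-1}A_\ast/\m^n$ with group $G$. This fiber is still flat and is functorial in $A$.

For $M\in\mathcal C$ killed by $\m^n$, define $Y(M)$ by \eqref{eq:syn}, with the degree zero part of $(\tilde A_n\otimes_{E_0}M)^G$ in place of $\pi_{2i}A$. The assertions follow from flatness and Galois descent.
\end{proof}

\begin{theorem}\label{thm:coinv}
For every $M\in\mathcal C$ there is an isomorphism of $W$-modules $H^3(Y(M))\cong M_G$.
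\end{theorem}
\begin{proof}
Fix an ideal $J$ as in Proposition \ref{prop:socle} that kills $M$, and work in the subcategory of objects killed by $J$. By Theorem \ref{thm:AS}, $Y$ of a simple object has no cohomology above degree $3$. So $\Phi=H^3Y$ is right exact. The left exact functor $\Phi(-)^\vee$ is then represented by an ind-object $D$, that is, by a discrete $E_0/J$-module with a continuous semilinear $G$-action.

\textbf{Step 1: an upper bound for $D$.} By Theorem \ref{thm:AS}, $\Phi(E_{2i}/\m)$ is $\F$ if $p+1$ divides $i$, and is zero otherwise. So $D$ has exactly one simple subobject, the trivial module $\F$.

We claim that the submodule $D[\m]$ killed by $\m$ equals $\F$. If not, it contains a nonsplit extension $0\to\F\to M'\to\chi\to0$ of $\F$-linear representations, with $\chi$ simple. The inclusion of $\F$ in $D$ extends to $M'$, so $\Phi(\F)\to\Phi(M')$ is nonzero.

On the other hand, the class of the extension is a $\mu_{p+1}$-eigenvector in $\Hom(G_1,\F)$. This space is spanned by $t_1$ and $t_1^p$, whose characters are distinct because $p\geq5$. So $M'$ comes from the comodule extension $h_0$ or $h_1$. By Lemma \ref{lem:prod}, the connecting map $H^2(Y(\chi))\to\Phi(\F)$ is surjective. This is a contradiction.

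Thus $D$ has a one-dimensional socle as a module over the Artinian ring $E_0/J$. It embeds in the injective hull of $\F$, so its length is at most that of $E_0/J$.

\textbf{Step 2: a lower bound for $D$.} By \eqref{eq:GH}, the functor $((-)_G)^\vee$ is represented by
\[
D_0=\big(E_4/(p^\infty,u_1^\infty)\big)[J]\cong E_{2i_J}/J,
\]
where the isomorphism is multiplication by $p^ev_1^m$. The socle of $D_0$ is generated by a multiple of $p^{e-1}v_1^{m-1}$. By Proposition \ref{prop:socle}, some functional on $\Phi(D_0)$ has nonzero restriction to $\Phi$ of the socle. The corresponding map $D_0\to D$ is nonzero on the socle, and is therefore injective. By Step 1 it is an isomorphism.
\end{proof}

\begin{corollary}\label{cor:coinv}
If $I=\m^r$ or $I=(p,v_1^r)$ with $r\leq N(i)$, then $W\otimes H^3(i;\OO/I)\cong(E_{2i}/I)_G$.
\end{corollary}
\begin{proof}
Combine Theorem \ref{thm:coinv} with Corollary \ref{cor:range}(c).
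\end{proof}

\section{Bockstein Spectral Sequences}
It remains to show that $H^3(X(i))$ does not change when the coefficients are reduced modulo $\m^{N(i)}$. We shall show that the kernel of the reduction consists of multiples of a high power of $p$, while its image is killed by a lower power.

\subsection{\texorpdfstring{$v_1$}{v1}-Bockstein}
\begin{proposition}\label{prop:modp}
For $i\geq3$, the dimension of $H^3(i;\OO/p)$ is the number of solutions of \eqref{eq:pairs}.
\end{proposition}
\begin{proof}
Put $N=N(i)$. Since $i-N(p-1)\leq p+1$, Corollary \ref{cor:range}(a) gives $H^3(i-N(p-1);\OO/p)=0$. Hence $H^3(i;\OO/p)=H^3(i;\OO/(p,v_1^N))$. By Corollary \ref{cor:coinv} and \eqref{eq:GH}, we must count the $G$-invariants in $E_{4-2i}/(p,u_1^\infty)$ with a pole of order at most $N$.

We adapt the computation of Miller, Ravenel and Wilson. By \cite[Prop.~5.4]{MRW}, there are elements $x_n\in v_2^{-1}\BP_\ast$ with $x_n\equiv v_2^{p^n}$ modulo $\m$ and
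\[
\eta_R(x_n)-x_n\doteq
\begin{cases}
v_1t_1^p&n=0,\\
v_1^{m_n}v_2^{p^n-p^{n-1}}t_1&n\geq1,
\end{cases}
\pmod{p,\ v_1^{m_n+1}}.
\]
In $E_\ast/p$, the element $x_n$ has a unique $(p-1)$-st root congruent to $u^{-(p+1)p^n}$ modulo $u_1$. For $s=s'p^n$ with $p\nmid s'$, let $y_s$ be the $(-s')$-th power of this root. It is fixed by $\mu_{p+1}$ and is congruent to $u^{(p+1)s}$. For $g\in G_1$, the leading term of $gy_s-y_s$ is a fixed unit times
\begin{equation}\label{eq:lead}
v_1u^{(p+1)(s+p-1)}t_1(g)^p\quad(n=0),\qquad v_1^{m_n}u^{(p+1)(s+(p-1)p^{n-1})}t_1(g)\quad(n\geq1).
\end{equation}

The $\mu_{p+1}$-invariants with a pole of order at most $N$ have a basis consisting of the elements $y_s/v_1^m$ with $i-2=(p+1)s+(p-1)m$ and $1\leq m\leq N$. The condition $m\leq N$ is equivalent to $s\geq1$. Such an element is $G$-invariant if $m\leq m_{\val_p(s)}$.

No nonzero combination of the remaining basis elements is invariant, because the leading terms given by \eqref{eq:lead} cannot cancel. Indeed, $t_1$ and $t_1^p$ are linearly independent functions on $G_1$, and the integer $s+(p-1)p^{n-1}$ has valuation $n-1$ and so determines $n$ and $s$.
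\end{proof}

\begin{definition}
An integer $i\geq3$ is a \emph{gap} if \eqref{eq:pairs} has no solution. Let $c(i)$ be the number of gaps smaller than $i$ and congruent to $i$ modulo $p-1$. Let $k(i)$ be the least $k\geq0$ with $N(i)<(p^2-1)p^k$.
\end{definition}

Below $(p+1)^2$, the integers $i\geq3$ that are not gaps are exactly the $(p+1)(s+1)$ with $1\leq s\leq p-1$.

\begin{lemma}\label{lem:gaps}
If $i$ is even and $i\geq(p+1)^2$, then $c(i)\geq3k(i)+6$.
\end{lemma}
\begin{proof}
The interval $[3,(p+1)^2)$ contains at least $p+3$ integers congruent to $i$ modulo $p-1$. Exactly two of them are not gaps. This gives at least $p+1\geq6$ gaps.

Choose $1\leq s_0\leq(p-1)/2$ with $2s_0\equiv i-2\pmod{p-1}$. For $n\geq1$, put $s_n=(s_0+1)p^n-1$ and consider the three integers
\begin{equation}\label{eq:gap}
2+(p+1)s_n+(p-1)\epsilon,\qquad\epsilon\in\{0,2,3\}.
\end{equation}
These are congruent to $i$, larger than $(p+1)^2$, and all distinct as $n$ and $\epsilon$ vary. We claim that they are gaps.

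A solution of \eqref{eq:pairs} for one of them has the form
\[
s=s_n-\tfrac{p-1}2t,\qquad m=\epsilon+\tfrac{p+1}2t,\qquad t\in\Z.
\]
If $t<0$, then $m\leq0$. If $t=0$, then $p\nmid s$ and $m\neq1$. So $t\geq1$. Then $m\geq3$, so $v=\val_p(s)$ is positive, and $m\leq m_v$ gives $t<2p^{v-1}$. It follows that $0<s_n+1-s<p^v$. But $0<s<p^{n+1}$ gives $v\leq n$, so $p^v$ divides both $s$ and $s_n+1$. This contradiction proves the claim.

Finally, suppose that $k=k(i)\geq1$. Then $i\geq(p-1)(p^2-1)p^{k-1}+3$. For $n\leq k$, the integers \eqref{eq:gap} are at most $\frac12(p+1)^2p^k+2p-2$. The first bound exceeds the second by
\[
\tfrac12(p+1)(p^2-5p+2)p^{k-1}-2p+5,
\]
which is positive for $p\geq5$. So we have found $3k$ further gaps below $i$.
\end{proof}

\subsection{\texorpdfstring{$v_0$}{v0}-Bockstein}
We bound the length of the $v_0$-towers using the Casimir operator of $\mathfrak{sl}_2$. The Lie algebra action that we use comes from the period map of Gross and Hopkins \cite{GH}, and was studied by Kohlhaase \cite{Koh}.

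\begin{lemma}\label{lem:cas}
If $N<(p^2-1)p^k$, then $p^{2k+3}i(i-2)$ annihilates $(E_{2i}/\m^N)_G$.
\end{lemma}
\begin{proof}
Let $R=W\langle u_1/p\rangle$ be the ring of integral functions on the disc $|u_1|\leq|p|$, and put $R_i=R\otimes_{E_0}E_{2i}$. The period map linearizes the action on this disc \cite{GH,DH}. That is, there are elements $z_0,z_1\in R_{-1}$ with
\[
R_i=W\langle z_1/z_0\rangle\,z_0^{-i},
\]
on which $G$ acts by the linear substitutions
\[
\begin{pmatrix}x&p\bar y\\ y&\bar x\end{pmatrix}\in SL_2(W).
\]
Here the bar is the Frobenius of $W$.

An element $g\in U$ acts trivially on $R_i/p$. So the series $\log g$ converges, and it acts as the corresponding element of $\mathfrak{sl}_2(W)$. The $W$-span of these elements has basis $p\mathsf h,\ p^2\mathsf e,\ p\mathsf f$, where $\mathsf h,\mathsf e,\mathsf f$ is the standard basis. The Casimir operator acts on homogeneous functions of degree $-i$ by $i(i-2)$. Hence, on $R_i$,
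\begin{equation}\label{eq:cas}
p(p\mathsf h)^2+2(p^2\mathsf e)(p\mathsf f)+2(p\mathsf f)(p^2\mathsf e)=p^3i(i-2).
\end{equation}

Consider the $G$-stable open lattice $L=E_{2i}+p^NR_i$. Since $E_{2i}\cap p^NR_i=\m^NE_{2i}$, it surjects equivariantly onto $E_{2i}/\m^N$.

Let $g\in U$. Then $t_1(g)\in\m$, and modulo $p$ we have
\[
gv_1=v_1,\qquad gv_2=v_2+v_1t_1(g)^p-v_1^pt_1(g).
\]
So $gu/u$ and $gu_1/u_1$ are congruent to $1$ modulo $u_1^{p+1}$ in $E_0/p$. Therefore $g-1$ raises the $u_1$-adic valuation on $E_{2i}/p$ by at least $p+1$. As $(p^2-1)p^k\geq N+1$ and $(g-1)R_i\subseteq pR_i$, we obtain
\[
(g-1)^{(p-1)p^k}L\subseteq pL.
\]
If $\val_p(n)=k+t$ with $t\geq1$, then $n-1\geq t(p-1)p^k$. It follows that each operator $p^k(g-1)^{n-1}/n$ preserves $L$. Hence $p^k(\log g)L\subseteq(g-1)L$.

Thus $p^k$ times each of $p\mathsf h$, $p^2\mathsf e$ and $p\mathsf f$ preserves $L$ and maps it into the kernel of $L\to L_G$. Multiplying \eqref{eq:cas} by $p^{2k}$ proves the lemma.
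\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:top}]
The statement for odd $i$ is Corollary \ref{cor:H3}. Put $H=H^3(X(i))=C_i\otimes\Z_p$. This is a finite group with $H/p=H^3(i;\OO/p)$, so (b) is Proposition \ref{prop:modp}.

Let $H_r$ be the image of $H^3(i;\m^r)\to H$. There are exact sequences
\[
0\to\m^{r-1}\xrightarrow{\ p\ }\m^r\to v_1^r\cdot\OO/p\to0.
\]
They show inductively that $H^4(i;\m^r)=0$. So Corollary \ref{cor:coinv} gives
\begin{equation}\label{eq:quot}
W\otimes H/H_r\cong(E_{2i}/\m^r)_G\qquad(r\leq N=N(i)).
\end{equation}
Together with Proposition \ref{prop:modp}, they also show that
\begin{equation}\label{eq:step}
H_r=pH_{r-1}\quad\text{whenever $i-r(p-1)$ is a gap.}
\end{equation}
To prove (a) we must show that $H_N=0$. We may assume that $H\neq0$, so that $i$ is even and is not a gap.

Case 1: $i<(p+1)^2$. Then $i=(p+1)(s+1)$ with $s\geq1$, the group $H$ is cyclic, and $N\geq2$. The integers $i-(p-1)$ and $i-2(p-1)$ are congruent to $2$ and $4$ modulo $p+1$, so they are gaps. Hence $H_2=p^2H$. Choose $g\in G_1$ such that $t_1(g)$ is a unit. Then
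\[
(g-1)(v_1u^{p-1-i})\equiv p\,t_1(g)u^{p-1-i}\pmod{\m^2},
\]
so $p$ annihilates $(E_{2i}/\m^2)_G$. By \eqref{eq:quot}, $pH\subseteq p^2H$. Therefore $H\cong\Z/p$ and $H_N\subseteq H_2=0$. This also proves (c).

Case 2: $i\geq(p+1)^2$. Put $k=k(i)$. Then $i\leq(p-1)(p^2-1)p^k+2<p^{k+3}$, so $\val_p(i(i-2))\leq k+2$. By Lemma \ref{lem:cas} and \eqref{eq:quot}, we have $p^{3k+5}H\subseteq H_N$. By \eqref{eq:step} and Lemma \ref{lem:gaps}, we have $H_N\subseteq p^{3k+6}H$. Since $H$ is a finite $p$-group, $H_N=0$.
\end{proof}

\section{Absolute K-groups via Linearization}
In this section $p$ is any odd prime, and $\gamma$ is a topological generator of $\Z_p^\times$.

\subsection{The Image of \texorpdfstring{$J$}{J}}
The map $\TC(\Sph)\to\TC(\Z)$ has been studied in \cite{MaS} and \cite{DR}. We need the following bound on its cokernel.

\begin{lemma}\label{lem:index}
Let $n\geq2$ be even. The cokernel of $\TC_{2n+1}(\Sph)\to\TC_{2n+1}(\Z)\cong\Z_p$ has order at most $|\Z_p/(\gamma^n-1)|$.
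\end{lemma}
\begin{proof}
It suffices to construct a homomorphism $\TC_{2n+1}(\Z)\to\Z_p$ and a class from $\TC(\Sph)$ on which its value is a unit multiple of $\gamma^n-1$.

Let $t\in\pi_{-2}\ku^{hS^1}$ be the standard orientation, and put $q=1+\beta t$. Let $\mathcal E$ be the $p$-completion of $\Z_p((q-1))$, with the endomorphism $\phi(q)=q^p$. An element $f\in\mathcal E$ defines a continuous function
\[
\hat f:\Z_p\to\Z_p,\qquad\hat f(x)=\operatorname{res}_{q=1}\big(q^xf\,dq/q\big).
\]
The function attached to $\phi f$ is $\hat f(x/p)$ on $p\Z_p$ and is zero elsewhere; see \cite{Col}. So the convergent sum
\[
\theta(f)=\sum_{k\geq0}\big(\hat f(\gamma p^k)-\hat f(p^k)\big)
\]
satisfies $\theta(\phi f)=\theta(f)$.

The spectrum $\sh(\ku)$ is even, and
\[
\pi_{2i}\ku^{tS^1}=\Big(\frac{\beta}{q-1}\Big)^i\Z_p[[q-1]],\qquad\pi_{2i}\sh(\ku)^{tS^1}=\Big(\frac{\beta}{q^p-1}\Big)^i\Z_p[[q-1]].
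\]
We regard both as subgroups of $\mathcal E\beta^i$. The map induced by $\ku^{\mathrm{triv}}\to\sh(\ku)$ is $\phi$. So is the Frobenius of $\sh(\ku)$: by naturality it fixes $\beta$ and sends $q^p$ to $q^{p^2}$, and hence it sends $q$ to $q^p$. Therefore $\theta$ is defined on $\TC_{2n+1}(\sh(\ku))$, which is the cokernel of $\can-\varphi$ on $\pi_{2n+2}$. We compose it with the map induced by $\THH(\Z)\simeq\sh(j)\to\sh(\ku)$.

The Frobenius of a trivial cyclotomic spectrum $A^{\mathrm{triv}}$ factors through the homotopy fixed points. So the boundary map $\Sigma^{-1}A^{tS^1}\to\Sigma A\otimes\mathbb{CP}^\infty_+$ extends naturally over $\TC(A^{\mathrm{triv}})$. Identify $\ku_{2n}(\mathbb{CP}^\infty)$ with the integer-valued polynomials in $x$ of degree at most $n$. By the residue formula for the boundary map, the extension for $A=\ku$ sends the class of $f\beta^{n+1}$ to $\pm\hat f$. For $A=\Sph$, its image contains every class killed by the circle transfer \cite{BHM}, \cite[\S IV.3]{NS}.

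The $n$-th Pontryagin power of the class of $\mathbb{CP}^1$ lies in $\pi^s_{2n}(\mathbb{CP}^\infty)$ and has Hurewicz image $x^n$. Project it to the $p$-adic summand of $\mathbb{CP}^\infty_+$ with cells in dimensions congruent to $2n$ modulo $2p-2$. This does not change the Hurewicz image. The circle transfer is supported on the summand with cells in dimensions congruent to $-2$, which is a different summand because $n$ is even. So the class lifts to $\TC_{2n+1}(\Sph)$. Up to sign, the value of $\theta$ on the lift is
\[
\sum_{k\geq0}(\gamma^n-1)p^{kn}=\frac{\gamma^n-1}{1-p^n}.\qedhere
\]
\end{proof}

\begin{proposition}\label{prop:onto}
If $n\geq2$ is even, then $\TC_{2n+1}(\ku)\to\TC_{2n+1}(\Z)$ is surjective.
\end{proposition}
\begin{proof}
Let $J_n\subseteq\pi_{2n-1}\Sph=\pi_{2n}BSL_1(\Sph)$ be the $p$-primary image of $J$. The $e$-invariant identifies it with $\pi_{2n}\ku_p/(\psi^\gamma-1)=\Z_p/(\gamma^n-1)$.

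The inclusion of units gives a map $J_n\to\TC_{2n}(\Sph,\Z)$, and we claim that it is injective. Map further to $\pi_{2n}$ of the homotopy fixed points of $\psi^\gamma$ on $\TC(\ku,\Z)$. This group contains $\TC_{2n+1}(\ku,\Z)/(\psi^\gamma-1)$. By naturality of the inclusion of units, the composite is
\[
J_n\cong\pi_{2n}\ku_p/(\psi^\gamma-1)\longrightarrow\TC_{2n+1}(\ku,\Z)/(\psi^\gamma-1).
\]
By Theorem \ref{thm:rel}, $\TC_{2n+1}(\ku,\Z)$ is the direct sum of $\pi_{2n}\ku_p$ and its torsion subgroup. Both are stable under $\psi^\gamma$, which proves the claim.

Next, $J_n$ maps to zero in $K_{2n}(\Sph)$. Indeed, the composite $BO\to BGL_1(\Sph)\to\Omega^\infty K(\Sph)$ factors through $\Omega^\infty\Sph$ \cite[\S3]{W82}. The retraction $K(\Sph)\to\Sph$ sends the image of a class $x\in\pi_{2n-1}\Sph$ to $\eta x$ \cite{BW}, which is zero at odd primes.

So $J_n$ embeds in the image of the boundary map $\TC_{2n+1}(\Z)\to\TC_{2n}(\Sph,\Z)$. By Lemma \ref{lem:index}, it is the whole image. It maps to zero in $\TC_{2n}(\ku,\Z)$, because $\pi_{2n}BSL_1(\ku)=0$. Hence the boundary map $\TC_{2n+1}(\Z)\to\TC_{2n}(\ku,\Z)$ is zero.
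\end{proof}

\subsection{Extension Problems}
\begin{proof}[Proof of Theorem \ref{thm:abs}]
For each odd prime $p$, the boundary map $K_n(\Z)\to K_{n-1}(\ku,\Z)\otimes\Z_p$ factors through $\TC_n(\Z)$, and it vanishes on classes that come from $\TC_n(\ku)$. By Theorem \ref{thm:Z}(a), all of $\TC_n(\Z)$ comes from $\TC(\Sph)$ if $n$ is even or $n=1$, and so does its torsion subgroup for every $n$. This covers $n\equiv3\pmod4$, where $K_n(\Z)$ is finite. The remaining degrees are covered by Proposition \ref{prop:onto}.

Invert $2$ from now on. We have shown that the sequences
\[
0\to K_n(\ku,\Z)\to K_n(\ku)\to K_n(\Z)\to0
\]
are exact. For $k\geq1$, the group $K_{4k+1}(\Z)$ is free of rank one, and the image of $J$ in $\pi_{4k-1}\Sph$ maps isomorphically onto $K_{4k-1}(\Z)$ \cite{Wei}. So the sequences split in odd degrees. The four formulas follow from Theorem \ref{thm:rel} and the vanishing of $C_i$ for odd $i$.

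Finally, consider the localization sequence $K(\Z)\to K(\ku)\to K(\KU)$ of \cite{BlM}. Its first map is $K(\ku)$-linear and sends $1$ to $0$. Since $K_\ast(\ku)\to K_\ast(\Z)$ is surjective, that map is zero on homotopy groups.
\end{proof}

\section{Further Questions}
Theorem \ref{thm:top} reduces $C_i\otimes\Z_p$ to a finite computation and gives the number of its cyclic summands. We have no closed formula for the orders of the summands when $i\geq(p+1)^2$. By \eqref{eq:GH}, finding one amounts to carrying out the computation of $H^0M^2$ in \cite[\S6]{MRW} for the subgroup $G$.

It is natural to ask whether Theorem \ref{thm:top}(a) holds at $p=3$, and what replaces it at $p=2$. We used $p\geq5$ in Lemma \ref{lem:dlog}, in separating the characters of $t_1$ and $t_1^p$, and in counting gaps.

The even groups also remain to be described beyond their orders. By \cite{DR}, the $K(1)$-localization of $K(\ku,\Z)$ at an odd prime is the completion of $\Sigma\KU\otimes\mathbb{CP}^\infty_+$. This suggests looking for a description of $K_{4k}(\ku,\Z)\otimes\Z_p$ as an explicit group of functions $\Z_p\to\mathbb Q_p/\Z_p$ modulo constants.

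\end{document}
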